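\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}

\begin{document}
\title{The integral Chow group of zero-cycles on a cubic hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generic fiber of a very general pencil of complex cubic hypersurfaces, of any dimension $n\geq 2$, has no integral decomposition of the diagonal, and we give examples of the same kind over every field with a discrete valuation. Modulo $2$, the Chow motive of such a cubic does not come from varieties of smaller dimension.
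\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $X$ be a smooth projective variety of dimension $n$ over a field $K$, and let $\CH_*(X)$ denote its Chow groups with integer coefficients. When $X$ is a hypersurface of small degree, much of what is known about these groups comes from decomposing a diagonal, and holds after tensoring with $\QQ$. For a cubic, the rational Chow groups of small dimension have rank one \cite{BS, ELV, O}. Diaz \cite{D} decomposed the small diagonal of a complex cubic and deduced that all products of cycles of positive codimension are rational multiples of powers of the hyperplane class.

With integer coefficients, even the case of zero-cycles is open. Let $\delta_X\in X(K(X))$ be the generic point. The \emph{torsion order} of $X$ is the least $N\geq 1$ for which $N\delta_X\in \CH_0(X_{K(X)})$ comes from $\CH_0(X)$, and is infinite if there is no such $N$ \cite{CL}. It equals $1$ exactly when the diagonal has an integral decomposition, that is, when $\CH_0(X)$ is universally trivial. This is the case for stably rational and for retract rational varieties \cite{CTP}, \cite[Lemma 7.5]{S2}. A smooth cubic containing a line has torsion order $1$ or $2$, and the problem is to decide which \cite{V2}.

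Over $\CC$, Hotchkiss \cite{H} and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} have recently shown that a very general hypersurface of degree at least $4$ has no decomposition of the diagonal, in every dimension. This leaves the cubics. The very general cubic threefold has torsion order $2$, by Engel, de Gaay Fortman and Schreieder \cite{EGS}, while there are stably rational smooth cubics in all dimensions, by Tschinkel and Zhang \cite{TZ}. In higher dimension, the known cubics without a decomposition of the diagonal live over non-closed fields. There are real cubics with disconnected real locus, the generic cubics of Chatzistamatiou and Levine \cite{CL}, and the examples of Colliot-Th\'el\`ene \cite{CT} over $p$-adic fields and fields of iterated Laurent series. Apart from the real case, these constructions need more and more parameters in the ground field as the dimension grows.

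We show that one parameter is enough in every dimension. What we prove is stronger than the absence of a decomposition. Say that $X$ has \emph{full support modulo $m$} if, for every dense open subset $U\subset X$, the class of $\delta_X$ has order exactly $m$ in $\CH_0(U_{K(X)})/m$.

\begin{Thm}\label{main}
Let $K$ be a field with a discrete valuation, and let $n\geq 2$. There is a smooth cubic hypersurface $X\subset\PP^{n+1}_K$ which contains a line, has full support modulo $2$, and has torsion order $2$. If $t$ is a uniformizer and the residue characteristic is not $2$, one may take
\begin{equation}\label{explicit}
v_0^3+v_0v_1^2+v_1v_2^2+t\,v_2v_3^2+\sum_{i=4}^{n+1}v_{i-1}v_i^2=0 .
\end{equation}
\end{Thm}

\noindent The theorem applies to $\CC(t)$, $\CC((t))$, all non-archimedean local fields and all global fields. By Proposition \ref{conseq}, the motive of $X$ modulo $2$ is not a summand of a sum of Tate twists of motives of varieties of dimension less than $n$. With rational coefficients, dimension $n-2$ always suffices for a complex cubic, by the method of \cite{BS}.

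Theorem \ref{main} follows from a statement for all degrees, whose hypothesis is a congruence.

\begin{Thm}\label{general}
Let $R$ be a discrete valuation ring with uniformizer $t$, fraction field $K$ and residue field $k$. Let $g\in R[y,z]$ be a cubic polynomial whose reduction defines a smooth cubic curve in $\PP^2_k$. Let $n\geq2$, $2\leq m<d$ and $e>d/m$ be integers. Let $X\subset\PP^{n+1}_K$ be a smooth hypersurface of degree $d$ having an affine equation $\Phi\in R[y,z,x_1,\dots,x_{n-1}]$ with
\begin{equation}\label{chain}
\Phi\equiv g(y,z)+t\,x_1^m+\sum_{i=2}^{n-1}x_{i-1}x_i^m \pmod{t^e}.
\end{equation}
Then $X$ has full support modulo $m$.
\end{Thm}

\begin{Cor}\label{pencil}
Let $n\geq 2$ and $d\geq 3$. Let $F_0,F_1$ be complex forms of degree $d$ in $n+2$ variables whose coefficients are algebraically independent over $\QQ$. Then the hypersurface $F_0+tF_1=0$ over $\CC(t)$ has full support modulo every $m$ with $2\leq m<d$. In particular, its torsion order is infinite or divisible by every such $m$. For $d=3$ and $n\geq4$, the torsion order is exactly $2$.
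\end{Cor}

\noindent We do not settle the problem for cubics of dimension at least $4$ over $\CC$ itself. Our argument uses that $t$ is a uniformizer, and it gives no information over an algebraically closed field.

The proof has two steps. We call the right side of \eqref{chain} a \emph{chain}. The first step is a specialization, in the tradition of Voisin \cite{V1}, Colliot-Th\'el\`ene and Pirutka \cite{CTP} and Schreieder \cite{S1}. As in the work of Lange and Schreieder \cite{LS}, we specialize on open subsets, so that no singularities have to be resolved. We use a valuation of $K(X)$ with ramification index $m^{n-1}$ over $K$. Its effect is to replace the single parameter $t$ by a separate generic coefficient for each link of the chain.

The second step removes the links one at a time. When the last coefficient tends to zero, the hypersurface degenerates to a cylinder. All zero-cycles on a cylinder vanish, so ordinary specialization says nothing. We construct instead a residue map, defined modulo $m$, with values in the zero-cycles on the base of the cylinder. This map does not distinguish the generic point from nearby points on the divisor where the last variable vanishes. We dispose of the cycles on that divisor by a global argument, which uses that the field of coefficients is purely transcendental. The induction ends on the curve $g=0$, where the identity of the Jacobian is not divisible. No unramified cohomology is used.

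Geometrically, \eqref{explicit} is a twisted form of a cubic on which a cyclic group of order $2^{n-1}$ acts with a flag of fixed divisors ending in an elliptic curve. For surfaces, Bogomolov and Prokhorov \cite{BP} showed that a fixed curve of positive genus obstructs stable linearizability. In higher dimension, fixed loci give the equivariant birational invariants of Kresch and Tschinkel \cite{KT}. These works suggest looking at such a flag, although the proof below does not use group actions.

\section{Preliminaries}

\subsection*{Conventions and Notation}
A variety is an integral separated scheme of finite type over a field. Open and closed subsets of a variety are defined over its ground field. We fix the following:
\begin{itemize}
\item $m\geq 2$, an integer, which is allowed to be divisible by the characteristic;
\item $T_j:=\Aff^2\times\Gm^j$ for $j\geq0$, an open subset of $\Aff^{j+2}$;
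\item $u_0:=1$, whenever $u_1,\dots,u_j$ are coordinates on $\Gm^j$.
\end{itemize}

\subsection{Three standard facts}
We use the localization sequence \cite[Proposition 1.8]{F} freely, together with the following.

\smallskip
\noindent\emph{Homotopy.} If $T$ is a non-empty open subset of $\Aff^N$ and $B$ is a scheme of finite type over the same field, then the pull-back
\begin{equation}\label{homotopy}
\CH_i(B)\longrightarrow \CH_{i+N}(T\times B)
\end{equation}
is surjective for all $i\in\ZZ$ \cite[Propositions 1.8 and 1.9]{F}. In particular, $\CH_i(T)=0$ for $i<N$.

\smallskip
\noindent\emph{Specialization.} Let $\OO$ be a discrete valuation ring with uniformizer $\pi$, fraction field $L$ and residue field $\kappa$. Let $\mathcal Y$ be a separated $\OO$-scheme of finite type. For a closed point $P\in\mathcal Y_L$ with closure $\overline P\subset\mathcal Y$, set
\[
\spe(P):=\dv(\pi|_{\overline P}).
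\]
This is a zero-cycle on $\mathcal Y_\kappa$, equal to zero if $\overline P$ misses $\mathcal Y_\kappa$. The map $\spe$ commutes with finite push-forward on the level of cycles, and it induces a homomorphism $\CH_0(\mathcal Y_L)\to\CH_0(\mathcal Y_\kappa)$ \cite[\S\S 20.1, 20.3]{F}. No properness is required.

\smallskip
\noindent\emph{Reciprocity.} Let $S$ be a normal integral scheme, essentially of finite type over a field, and let $a,b$ be non-zero rational functions on $S$. The tame symbol along a prime divisor $D$ is
\[
\partial_D\{a,b\}:=(-1)^{v_D(a)v_D(b)}\bigl(a^{v_D(b)}b^{-v_D(a)}\bigr)\big|_D .
\]
It is multiplicative in $a$ and in $b$. At every point $s\in S$ of codimension $2$,
\begin{equation}\label{recip}
\sum_{D\ni s}\operatorname{ord}_s\bigl(\partial_D\{a,b\}\bigr)=0 .
\end{equation}
This is the statement that the Gersten sequence for Milnor $K$-theory is a complex \cite{K, R}.

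\subsection{Full support}
Let $X$ be smooth, projective and geometrically integral of dimension $n\geq1$ over $K$, and put $L=K(X)$. The group $\CH_0(U_L)$ is the direct limit of the groups $\CH_n(U'\times U)$ over the dense open subsets $U'\subset X$. Hence $X$ has full support modulo $m$ if and only if a relation
\begin{equation}\label{relation}
N\Delta_X=m\Gamma+\Gamma'\ \text{ in }\CH_n(X\times X),
\end{equation}
with $\Gamma'$ supported on $(D\times X)\cup(X\times D)$ for some closed $D\subsetneq X$, forces $m\mid N$.

\begin{Prop}\label{conseq}
Suppose that $X$ has full support modulo $m$.
\begin{enumerate}
\item The torsion order of $X$ is infinite or divisible by $m$.
\item Modulo $m$, the diagonal is not a sum of correspondences that factor through smooth projective varieties of dimension less than $n$.
\item If $V$ is a variety of dimension $n-1$, then every dominant rational map $V\times\PP^1\dashrightarrow X$ has degree divisible by $m$.
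\end{enumerate}
\end{Prop}

\begin{proof}
(1) If $N\delta_X$ is equivalent to a zero-cycle defined over $K$, let $U$ be the complement of the support of that cycle. Then $N\delta_X=0$ in $\CH_0(U_L)$.

(2) Let $\alpha\in\CH_a(X\times V)$ and $\beta\in\CH_b(V\times X)$, where $a+b-\dim V=n$ and $\dim V<n$. Then $a<n$ or $b<n$. So $\beta\circ\alpha$ is supported on $D\times X$ or on $X\times D$ for some closed $D\subsetneq X$. A sum as in the statement would therefore give \eqref{relation} with $N=1$.

(3) Let $N$ be the degree. Choose dense open subsets $U\subset X$ and $U'\subset V\times\Aff^1$ such that the map restricts to a finite flat morphism $p:U'\to U$. By \eqref{homotopy} and localization, $\CH_0(U'_L)=0$. Hence $N\delta_X=p_*p^*\delta_X=0$ in $\CH_0(U_L)$.
\end{proof}

\noindent The next two lemmas are classical. The first starts our induction, and the second gives the upper bound in Theorem \ref{main}.

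\begin{Lem}\label{elliptic}
A smooth plane cubic curve $E$ has full support modulo $m$.
\end{Lem}

\begin{proof}
In \eqref{relation}, the cycle $\Gamma'$ is a sum of fibers of the two projections, so it acts as zero on the Jacobian of $E$. Thus $[N]=[m]\circ\Gamma_*$ as endomorphisms of the Jacobian. Taking degrees gives $m^2\mid N^2$.
\end{proof}

\begin{Lem}\label{line}
Let $X$ be a smooth cubic hypersurface of dimension at least $2$ over $K$ containing a $K$-line $\ell$. Then its torsion order divides $2$.
\end{Lem}

\begin{proof}
Let $o\in\ell(K)$. If $\delta_X$ lies on an $L$-line of $X_L$ that meets $\ell$, then $\delta_X=o$ in $\CH_0(X_L)$. Otherwise, the plane spanned by $\ell$ and $\delta_X$ cuts $X_L$ in $\ell$ and a conic $Q$, which passes through $\delta_X$ and contains no $L$-line. Some line in this plane cuts $Q$ in $2\delta_X$: take the tangent line, or any line through $\delta_X$ if $Q$ is singular there. The line $\ell$ cuts $Q$ in a cycle of degree $2$ supported on $\ell$. Hence $2\delta_X=2o$ in $\CH_0(X_L)$.
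\end{proof}

\section{Generic chains}

\subsection{A residue map}\label{sec-res}
Let $\OO$ be the local ring of a smooth $k$-variety at the generic point of a prime divisor. Write $\pi$, $L$ and $\kappa$ for a uniformizer, the fraction field and the residue field. Let $\VV:=T_j\times\Spec\OO$ for some $j\geq 0$, and let $f$ be a regular function on $\VV$ whose restriction to $\VV_\kappa$ is not zero. Put
\[
Z:=\{f=0\}\subset\VV_\kappa,\qquad Y:=\{f=\pi w^m\}\subset\VV_L\times\Aff^1,
\]
where $w$ is the coordinate on $\Aff^1$. The projection $\rho:Y\to\VV_L$ is finite. For a zero-cycle $c$ on $Y$, define
\[
\phi(c):=\text{the part of the zero-cycle }\spe(\rho_*c)\text{ that is supported on }Z.
\]

\begin{Prop}\label{residue}
The map $\phi$ induces a homomorphism
\[
\phi:\CH_0(Y)\longrightarrow\CH_0(Z)/m .
\]
\end{Prop}

\begin{proof}
Let $C\subset Y$ be an integral closed curve and let $\psi\in L(C)^\times$. We must show that $\phi(\dv\psi)$ vanishes in $\CH_0(Z)/m$.

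Let $S$ be the normalization, in the field $L(C)$, of the closure of $\rho(C)$ in $\VV$. The map $\nu:S\to\VV$ is finite, and $S_L$ is the normalization of $C$. Since $S$ is integral and flat over $\OO$, its special fiber is empty or of pure dimension one, and the closed points of the special fiber have codimension $2$ in $S$. For a closed point $P\in S_L$ we have
\[
\partial_{\overline P}\{\psi,\pi\}=\pi^{-v_P(\psi)} .
\]
Applying \eqref{recip} at the closed points of $S_\kappa$ gives an equality of zero-cycles
\begin{equation}\label{vertical}
\spe(\rho_*\dv\psi)=\nu_*\sum_Pv_P(\psi)\spe(P)=\sum_D\nu_*\dv\bigl(\partial_D\{\psi,\pi\}\bigr),
\end{equation}
where $D$ runs over the irreducible components of $S_\kappa$. We treat the terms on the right one at a time.

Suppose that $\nu(D)\subset Z$. Then the corresponding term is supported on $Z$ and is rationally equivalent to zero on $Z$.

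Suppose that $\nu(D)\not\subset Z$. Then $f$ is a unit at the generic point of $D$. In particular, $f$ and $w$ are non-zero in $L(C)$, and $\pi=fw^{-m}$ there. By multiplicativity,
\[
\partial_D\{\psi,\pi\}=(f|_D)^{-v_D(\psi)}\cdot\partial_D\{\psi,w\}^{-m}.
\]
Modulo $m$, the corresponding term of \eqref{vertical} is therefore equal, as a cycle, to
\[
-v_D(\psi)\,\nu_*\dv(f|_D).
\]
The cycle $\nu_*\dv(f|_D)$ is supported on $Z$. It represents the image of $\nu_*[D]$ under intersection with the Cartier divisor $Z$,
\[
\CH_1(\VV_\kappa)\longrightarrow\CH_0(Z)
\]
(see \cite[\S 2.6]{F}). But $\CH_1(\VV_\kappa)=0$ by \eqref{homotopy}, because $\VV_\kappa$ is an open subset of an affine space of dimension at least $2$.

In both cases, the part of the term that is supported on $Z$ vanishes in $\CH_0(Z)/m$.
\end{proof}

\subsection{The generic chain}
Let $k$ be any field, and let $g\in k[y,z]$ be an affine equation of a smooth plane cubic curve. For $j\geq0$, use coordinates $(y,z,M_1,\dots,M_j)$ on $T_j$ and set
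\[
B_j:=\{g(y,z)+M_1+\dots+M_j=0\}\subset T_j .
\]
This is a $k$-variety of dimension $j+1$. Let $L_j:=k(B_j)$, and write $(\eta,a_1,\dots,a_j)\in B_j(L_j)$ for the generic point, where $\eta\in\Aff^2(L_j)$. The \emph{generic chain} of length $j$ is the $L_j$-scheme
\[
Y_j:=\Bigl\{g(y,z)+\sum_{i=1}^ja_iu_{i-1}u_i^m=0\Bigr\}\subset (T_j)_{L_j},
\]
with coordinates $(y,z,u_1,\dots,u_j)$. It comes with an $L_j$-point and a morphism of $k$-schemes
\[
\delta_j:=(\eta,1,\dots,1),\qquad q_j:Y_j\to B_j,\quad (y,z,u)\mapsto\bigl(y,z,(a_iu_{i-1}u_i^m)_{i}\bigr).
\]
Note that $q_j(\delta_j)$ is the generic point of $B_j$.

\begin{Thm}\label{generic}
For every $j\geq 0$ and every dense open subset $B^\circ\subset B_j$, the class of $\delta_j$ has order $m$ in $\CH_0(q_j^{-1}B^\circ)/m$.
\end{Thm}

\begin{proof}
For $j=0$, we have $Y_0=(B_0)_{L_0}$, and the statement is Lemma \ref{elliptic}. Let $j\geq1$ and assume the statement for $j-1$.

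Forgetting $M_j$ identifies $B_j$ with $T_{j-1}\setminus B_{j-1}$. Thus
\[
L:=L_j=k(\eta,a_1,\dots,a_{j-1})
\]
is the function field of $T_{j-1}$. Let $\OO\subset L$ be the local ring of $T_{j-1}$ at the generic point of $B_{j-1}$. Its residue field is $L_{j-1}$, the elements $a_1,\dots,a_{j-1}$ are units of $\OO$, and
\[
\pi:=g(\eta)+a_1+\dots+a_{j-1}=-a_j
\]
is a uniformizer. We apply \S\ref{sec-res} with
\[
\VV=T_{j-1}\times\Spec\OO,\qquad f=u_{j-1}^{-1}\Bigl(g(y,z)+\sum_{i=1}^{j-1}a_iu_{i-1}u_i^m\Bigr),\qquad w=u_j .
\]
Then $Z=Y_{j-1}$, and $Y_j$ is the open subset $\{w\neq0\}$ of $Y$. The point $\rho(\delta_j)$ extends to the $\OO$-point $(\eta,1,\dots,1)$ of $\VV$, which reduces to $\delta_{j-1}$. Hence
\begin{equation}\label{delta}
\phi(\delta_j)=\delta_{j-1}.
\end{equation}
The formula
\[
q(y,z,u):=\bigl(y,z,(a_iu_{i-1}u_i^m)_{i<j}\bigr)
\]
defines a morphism $q:\VV\to T_{j-1}$ on all of $\VV$. It restricts to $q_{j-1}$ on $Z$, and $q\circ\rho$ restricts to $q_j$ on $Y_j$.

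It remains to control the cycles on $W:=\{w=0\}\subset Y$. We identify $W$ with $\{f=0\}\subset\VV_L$, so that $q$ maps $W$ to $B_{j-1}$.

\begin{Lem}\label{branch}
Every zero-cycle on $W$ is rationally equivalent on $W$ to one supported on $q^{-1}(\Sigma)$, for some finite set $\Sigma$ of closed points of $B_{j-1}$.
\end{Lem}

\begin{proof}
Let $\mathcal W\subset T_{j-1}\times T_{j-1}$ be the $k$-scheme of pairs $((\eta,a),(y,z,u))$ satisfying
\[
g(y,z)+\sum_{i<j}a_iu_{i-1}u_i^m=0,
\]
where $\eta$ and $a$ are now regarded as coordinates. Then $W$ is the generic fiber of the first projection. As $\dim T_{j-1}=j+1$, the restriction $\CH_{j+1}(\mathcal W)\to\CH_0(W)$ is surjective. The map
\[
\mathcal W\longrightarrow T_{j-1}\times B_{j-1},\qquad \bigl((\eta,a),(y,z,u)\bigr)\longmapsto\bigl((\eta,u),\,(y,z,(a_iu_{i-1}u_i^m)_i)\bigr)
\]
is an isomorphism, since one recovers $a_i$ as $M_iu_{i-1}^{-1}u_i^{-m}$. Its second component restricts to $q$ on $W$. By \eqref{homotopy}, every class in $\CH_{j+1}(\mathcal W)$ is the pull-back of a zero-cycle on $B_{j-1}$. The lemma follows.
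\end{proof}

We can now finish the induction. Suppose that $N\delta_j\in m\CH_0(q_j^{-1}B^\circ)$. Let $D$ be the closure of $B_j\setminus B^\circ$ in $T_{j-1}$. Each component of $D$ has dimension at most $j$ and meets the complement of $B_{j-1}$. Since $B_{j-1}$ is irreducible of dimension $j$, it is not contained in $D$. By localization,
\[
N\delta_j=c+c'+mc''\quad\text{in }\CH_0(Y),
\]
with $c$ supported on $(q\circ\rho)^{-1}(D)$ and $c'$ supported on $W$. By Lemma \ref{branch}, after adding finitely many closed points to $D$, we may absorb $c'$ into $c$. We still have $B_{j-1}\not\subset D$, because $\dim B_{j-1}\geq1$.

The set $q^{-1}(D)$ is closed in $\VV$, so $\phi(c)$ is supported on $q_{j-1}^{-1}(B_{j-1}\cap D)$. Proposition \ref{residue} and \eqref{delta} then give
\[
N\delta_{j-1}=0\quad\text{in }\CH_0\bigl(q_{j-1}^{-1}(B_{j-1}\setminus D)\bigr)/m .
\]
By the inductive hypothesis, $m\mid N$.
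\end{proof}

\section{Proof of Theorem \ref{general}}

\noindent Put $r:=n-1$ and $L:=K(X)$. We apply the notation of the previous section to the residue field $k$ and the reduction $\bar g$ of $g$. The goal is to specialize $(X_L,\delta_X)$ to $(Y_r,\delta_r)$ in such a way that any given dense open subset of $X$ specializes to a set of the form $q_r^{-1}B^\circ$.

In the ring $K[y,z,x_1^{\pm1},\dots,x_r^{\pm1}]$, consider the monomials
\[
M_1:=t\,x_1^m,\qquad M_i:=x_{i-1}x_i^m\quad(2\leq i\leq r),\qquad \varpi:=x_r^{(-1)^r}.
\]
Solving successively for $x_{r-1},\dots,x_1$ and $t$, we find
\begin{equation}\label{monomials}
x_i=\varpi^{(-1)^im^{r-i}}N_i\quad(1\leq i\leq r),\qquad t=\varpi^{m^r}N_0,
\end{equation}
where $N_0,\dots,N_r$ are Laurent monomials in $M_1,\dots,M_r$. So the passage from $(t,x_1,\dots,x_r)$ to $(M_1,\dots,M_r,\varpi)$ is an invertible monomial change of variables. This is the reason that one parameter suffices. Treating the $M_i$ and $\varpi$ as indeterminates, define
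\[
A:=R[y,z,M_1^{\pm1},\dots,M_r^{\pm1},\varpi]\big/\bigl(t-\varpi^{m^r}N_0\bigr).
\]
Then
\[
A[1/\varpi]=K[y,z,x_1^{\pm1},\dots,x_r^{\pm1}],\qquad A/\varpi A=k[y,z,M_1^{\pm1},\dots,M_r^{\pm1}].
\]

\begin{Lem}\label{model}
The ring $A$ is a subring of $A[1/\varpi]$ containing $\Phi$, and
\[
\Phi\equiv\bar g+M_1+\dots+M_r\pmod{\varpi A}.
\]
The ring $A':=A/\Phi A$ is a domain with fraction field $L$. Its localization $\OO$ at the prime $\varpi A'$ is a discrete valuation ring with uniformizer $\varpi$ and residue field $L_r$.
\end{Lem}

\begin{proof}
We use the following remark twice. If $\varpi$ is a non-zero-divisor in a ring $B$, and $b\in B$ is a non-zero-divisor modulo $\varpi$, then $\varpi$ is a non-zero-divisor in $B/bB$. Taking $b=t-\varpi^{m^r}N_0$ shows that $A\subset A[1/\varpi]$.

By \eqref{chain}, we have $\Phi=g+M_1+\dots+M_r+t^eP$, where $P$ has coefficients in $R$ and degree at most $d$. By \eqref{monomials}, every monomial of $t^eP$ involves $\varpi$ to a power at least
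\[
em^r-dm^{r-1}>0 .
\]
This proves that $\Phi\in A$ and gives the congruence.

Taking $b=\Phi$ in the remark shows that $A'\subset A'[1/\varpi]$. The latter is the coordinate ring of the dense open subset $X'\subset X$ on which the $x_i$ are defined and invertible. Hence $A'$ is a domain with fraction field $L$. Finally, $A'/\varpi A'$ is the coordinate ring of $B_r$. So $\OO$ is a Noetherian local domain whose maximal ideal is generated by $\varpi\neq0$, and its residue field is $L_r$.
\end{proof}

Write $\delta_X=(\eta,\xi_1,\dots,\xi_r)$, with $\eta\in\Aff^2(L)$ and $\xi_i\in L^\times$. Let $\alpha_i$ and $\pi$ be the values of $M_i$ and $\varpi$ at this point. Then $\pi$ is a uniformizer of $\OO$, and $(\eta,\alpha_1,\dots,\alpha_r)$ is an $\OO$-point of $T_r$ which reduces to the generic point of $B_r$. The substitution $x_i=\xi_iu_i$ restricts to an $R$-algebra homomorphism
\[
\lambda:A\longrightarrow\OO[y,z,u_1^{\pm1},\dots,u_r^{\pm1}],\qquad M_i\mapsto\alpha_iu_{i-1}u_i^m,\quad \varpi\mapsto\pi u_r^{(-1)^r}.
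\]
Consequently, for every $h\in A$ with image $\bar h\in A/\varpi A$,
\begin{equation}\label{reduction}
\lambda(h)\equiv\bar h\bigl(y,z,(a_iu_{i-1}u_i^m)_i\bigr)\pmod\pi .
\end{equation}

Now let $U\subset X$ be a dense open subset, and suppose that $N\delta_X\in m\CH_0(U_L)$. Choose a non-zero function in $A'[1/\varpi]$ that vanishes on $X'\setminus U$. After multiplying it by a suitable power of $\varpi$, we may assume that it lies in $A'$ but not in $\varpi A'$. Lift it to $h\in A$. Then $B^\circ:=B_r\cap\{\bar h\neq0\}$ is a dense open subset of $B_r$. Consider the $\OO$-scheme
\[
\mathcal Y:=\{\lambda(\Phi)=0,\ \lambda(h)\neq0\}\subset T_r\times\Spec\OO .
\]
It has the following properties.
\begin{itemize}
\item The substitution $x_i=\xi_iu_i$ identifies its generic fiber with an open subset of $U_L$.
\item Its special fiber is $q_r^{-1}B^\circ\subset Y_r$, by \eqref{reduction} and Lemma \ref{model}.
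\item It has the section $(\eta,1,\dots,1)$, since $h(\delta_X)$ is a unit of $\OO$. This section restricts to $\delta_X$ on the generic fiber and to $\delta_r$ on the special fiber.
\end{itemize}
Restricting our relation to $\mathcal Y_L$ and specializing, we obtain $N\delta_r\in m\CH_0(q_r^{-1}B^\circ)$. By Theorem \ref{generic}, $m\mid N$. This proves Theorem \ref{general}. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{pencil}}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{conseq}(1) and Lemma \ref{line}, it suffices to find a smooth cubic that contains a $K$-line and satisfies \eqref{chain} with $d=3$ and $m=e=2$.

Take $g=z^2+z-y^3$ if the residue characteristic is not $3$, and $g=z^2-y^3-y$ if it is $3$. Let $C$ be the homogenization of the right side of \eqref{chain} with respect to a new variable $x_0$. It vanishes on the line
\[
\ell=\{y=x_0=x_1=\dots=x_{n-2}=0\}.
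\]
Let $I$ be the $R$-module of cubic forms over $R$ vanishing on $\ell$. Over an algebraically closed field, every smooth cubic of dimension at least $2$ contains a line, and all lines are projectively equivalent. So the smooth cubics form a non-empty Zariski open subset of the affine space associated with $I\otimes K$. Since $R$ is infinite, the subset $C+t^2I$ is Zariski dense in that space. It therefore contains a smooth cubic.

Now suppose that the residue characteristic is not $2$. We claim that over any field of characteristic different from $2$, a form
\[
v_0^3+\sum_{i=1}^sc_iv_{i-1}v_i^2\qquad(c_i\neq0)
\]
defines a smooth hypersurface. Put $\mu_i=c_iv_{i-1}v_i^2$. At a singular point, applying $v_i\,\partial/\partial v_i$ gives $2\mu_s=0$ and $2\mu_i+\mu_{i+1}=0$ for $1\leq i<s$. Hence all the $\mu_i$ vanish, and the equation gives $v_0=0$. The derivatives with respect to $v_0,v_1,\dots,v_{s-1}$ then give $v_1=0$, $v_2=0$, \dots, $v_s=0$ in turn. This proves the claim.

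It follows that \eqref{explicit} is smooth over $K$, and that $v_0^3+v_0v_1^2+v_1v_2^2$ defines a smooth curve over the residue field. On the chart $v_2=1$, the equation \eqref{explicit} is the right side of \eqref{chain} with $g=v_0^3+v_0v_1^2+v_1$. Finally, \eqref{explicit} contains the line on which all coordinates other than $v_1$ and $v_3$ vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pencil}]
The hypersurface $X=\{F_0+tF_1=0\}$ is smooth over $\CC(t)$, because $F_0$ is smooth. Fix $m$ with $2\leq m<d$ and an integer $e>d/m$. Suppose that we have a relation \eqref{relation} over $\CC(t)$. It involves finitely many cycles and rational functions. So it already holds over $k_1(t)$, for some finitely generated subfield $k_1\subset\CC$ containing the field $k_0$ generated by the coefficients of $F_0$ and $F_1$.

Take $g=z^2+z-y^3$. Homogenize the right side of \eqref{chain} to degree $d$ and write it as $G_0+tG_1$, where $G_0$ and $G_1$ have rational coefficients. The field $k_0$ is the function field of the affine space over $\QQ$ of pairs of forms of degree $d$. The order of vanishing at the point $(G_0,G_1)$ is a discrete valuation of $k_0$. Since $k_1$ is finitely generated over $k_0$, this valuation extends to a discrete valuation $v_1$ of $k_1$. We rescale $v_1$ so that its value group is $e\ZZ$, and extend it to $k_1(t)$ by
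\[
v\Bigl(\sum_ic_it^i\Bigr):=\min_i\bigl(v_1(c_i)+i\bigr).
\]
Then $v$ is a discrete valuation with uniformizer $t$ and residue characteristic zero, and
\[
F_0+tF_1\equiv G_0+tG_1\pmod{t^e}.
\]
Theorem \ref{general} applies over $k_1(t)$ and gives $m\mid N$. So $X$ has full support modulo $m$, and the assertion on divisibility follows from Proposition \ref{conseq}(1).

If $d=3$ and $n\geq4$, the base locus $F_0=F_1=0$ contains a line, because $2n-8\geq0$ \cite[Th\'eor\`eme 2.1]{DM}. This line lies on $X$, and Lemma \ref{line} shows that the torsion order is $2$.
\end{proof}

\end{document}
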